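\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\allowdisplaybreaks[1]
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\m}{{\boldsymbol{m}}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}

\title[Inversion formula for the Hubbard model]{Inversion and Plancherel formula for the Hubbard model on the infinite chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the inversion formula and the Plancherel theorem for the Bethe wave functions of the Hubbard model on the infinite chain, for any number of electrons and any non-zero real coupling. It follows that Takahashi's $k$-$\Lambda$ strings account for all bands of bound states, and that the scattering is asymptotically complete and factorized.
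\end{abstract}

\maketitle

\section*{Introduction}

The Hubbard model describes electrons of spin $\frac12$ that hop between neighbouring sites of a lattice and acquire an energy $U$ when two of them share a site. Lieb and Wu \cite{LW} solved the one-dimensional model by the nested Bethe ansatz (cf.\ \cite{Ya,EFGKK}). Takahashi \cite{Ta} postulated that the momenta of the electrons are either real or grouped into so-called $k$-$\Lambda$ strings, each consisting of an even number of momenta. This string hypothesis underlies the thermodynamics of the model. Assuming it, Essler, Korepin and Schoutens \cite{EKS} obtained the correct number of states on a finite ring.

On a ring the strings are only approximate. For $N$ electrons on the infinite chain they describe exact bound states. Murakami and G\"ohmann \cite{MG} constructed these bound states algebraically and computed their scattering matrices. This leaves the problem of completeness: do the scattering states of electrons and strings span the $N$-electron Hilbert space?

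If $N=2$, then fixing the total momentum $P$ reduces the problem to a point perturbation of the discrete Laplacian on $\Z$. For $U>0$ one finds a single bound state, of energy $(U^2+8+8\cos P)^{1/2}$, besides the scattering states. For general $N$ the problem has, to our knowledge, remained open. The general theorems on asymptotic completeness \cite{SS,Gr} use the quadratic kinetic energy and do not apply on a lattice. The closest work we know is that of Ishiyama, Fujimoto and Sasamoto \cite{IFS}, who express the propagator as a multiple contour integral in the spirit of Tracy and Widom \cite{TW}. A formula of that type involves unbounded Bethe waves and is not a spectral decomposition.

The corresponding problem has been solved for several models whose two-body amplitude is a scalar. We mention Babbitt and Thomas \cite{BT} for the Heisenberg ferromagnet, Babbitt and Gutkin \cite{BG} for the XXZ chain, Oxford \cite{Ox} and Heckman and Opdam \cite{HO} for the attractive Bose gas, and Borodin, Corwin, Petrov and Sasamoto \cite{BCPS} for a family of stochastic particle systems. The Hubbard model differs from these in two ways. Its amplitude is a matrix, and this matrix depends on a momentum $z$ through the two-to-one function $z-z^{-1}$. As a result, more polar hypersurfaces pass through a long string than its codimension.

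In this paper we solve the problem for every $N$ and every real $U\ne0$. We construct an explicit unitary transform that diagonalizes the Hamiltonian. For $U>0$ it identifies the system with a free gas of electrons and of spinless bound states of $2m$ electrons $(m=1,2,\dots)$, whose energies are
\[
E_m(P)=\sqrt{m^2U^2+8+8(-1)^{m-1}\cos P}.
\]
We determine the Plancherel measure and show that the inverse transform is the wave operator. In particular the wave operators are complete, and there are no further bands of bound states.

Our method is the residue calculus by which Honda, Oda and Shimeno \cite{HOS}, following \cite{Sh}, inverted the hypergeometric Fourier transform of type $BC$. One starts from a non-symmetric integral over a distant contour and moves the variables one at a time to a common contour. The unwanted poles of each residue are cancelled by zeros of the other factors. One can then symmetrize, and the remaining iterated residues form strings. Here this is done in two stages: electrons are first bound into pairs, and pairs are then bound into strings. Only simple poles occur at either stage. We also borrow Rosenberg's idea \cite{Ro} of combining a one-sided support property with symmetry, and a form of the string expansion of Borodin and Corwin \cite[Proposition~3.2.1]{BC}. We prove all these statements in the form in which we need them.

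The contents are as follows. Section~\ref{s:bethe} recalls the Bethe wave functions and locates their zeros. In Section~\ref{s:contour} we introduce the contour integral and state a first form of the inversion formula (Theorem~\ref{t:first}). Section~\ref{s:tempered} treats the strings, their norms, and the wave functions attached to them. In Section~\ref{s:partial} we carry out the first stage of the residue calculus. In Section~\ref{s:inversion} we obtain the final form of the inversion formula (Theorem~\ref{t:main}), the Plancherel theorem with asymptotic completeness (Theorem~\ref{t:plancherel}), and the classification of bound states (Corollary~\ref{c:bound}).

\section{Bethe wave functions}\label{s:bethe}

In this section we fix notation and establish the algebraic properties of the Bethe wave functions. We refer to \cite{EFGKK} for background.

Let $V=\C^2$. We use the standard bases of tensor powers of $V$, and write ${}^tA$ and $A^*$ for the transpose and the adjoint. The group $W=\mathfrak S_N$ acts on $N$-tuples by $(wz)_{w(i)}=z_i$. It acts likewise on $V^{\otimes N}$, by operators $\Pi_w$. Let $r_i$ be the transposition $(i,i+1)$ and put $\Pi_i=\Pi_{r_i}$. Let $\eps\in V\otimes V$ be a real antisymmetric unit vector, so that $1-\Pi_1=2\,\eps\,{}^t\eps$ on $V\otimes V$. Since $\bigwedge^3V=0$, on $V^{\otimes3}$ we have
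\begin{equation}\label{e:wedge}
(1-\Pi_2+\Pi_1\Pi_2)(1-\Pi_1)=\sum_{w\in\mathfrak S_3}\sgn(w)\Pi_w=0.
\end{equation}

A function $f:\Z^N\to V^{\otimes N}$ is called antisymmetric if $f(wx)=\sgn(w)\Pi_wf(x)$ for all $w\in W$. It is determined by its restriction to
\[
C=\{x\in\Z^N\,;\,x_1\le\dots\le x_N\}.
\]
Let $W_x$ be the stabilizer of $x$, and let $\mathcal H$ be the Hilbert space of antisymmetric functions with $\|f\|^2=\sum_{x\in C}|W_x|^{-1}|f(x)|^2<\infty$. With respect to the weight $|W_y|^{-1}$, the identity operator has the kernel
\[
\delta(x,y)=\delta_{xy}\sum_{w\in W_x}\sgn(w)\Pi_w\qquad(x,y\in C).
\]
The Hubbard Hamiltonian is the bounded self-adjoint operator
\[
Hf(x)=-\sum_{j=1}^N\bigl(f(x+\one_j)+f(x-\one_j)\bigr)+U\,\#\{i<j\,;\,x_i=x_j\}\,f(x),
\]
where $\one_j$ is the $j$-th unit vector. Multiplication by $(-1)^{x_1+\dots+x_N}$ transforms $H$ for the coupling $U$ into $-H$ for the coupling $-U$. Hence we assume $U>0$ throughout, and we put $u=U/2$.

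Put $s(z)=z-z^{-1}$. This function maps the unit circle onto the segment $I=\ii\,[-2,2]$. For $\sigma\notin I$ the equation $s(z)=\sigma$ has the roots $\zeta(\sigma)$ and $-1/\zeta(\sigma)$, where $|\zeta(\sigma)|>1$. Put $\omega=\zeta+\zeta^{-1}$. Then $\zeta$ and $\omega$ are odd, commute with complex conjugation, and satisfy
\[
\omega(\sigma)^2=\sigma^2+4,\qquad \zeta'/\zeta=1/\omega .
\]
The level curves of $|\zeta|$ are the ellipses with foci $\pm2\ii$. For $z\in(\C^\times)^N$ we write $s_j=s(z_j)$, $z^x=\prod_jz_j^{x_j}$ and $z^{-1}=(z_j^{-1})_j$.

Yang's operators
\[
S_i(\Delta)=\frac{U-\Delta\,\Pi_i}{\Delta-U}
\]
satisfy $S_i(0)=-1$, $S_i(\infty)=-\Pi_i$, $S_i(\Delta)S_i(-\Delta)=1$, and the Yang--Baxter equation
\[
S_i(a)S_{i+1}(a+b)S_i(b)=S_{i+1}(b)S_i(a+b)S_{i+1}(a).
\]
Hence there are unique rational functions $S_w(z)$ of $s_1,\dots,s_N$ with
\[
S_{r_i}(z)=S_i(s_i-s_{i+1}),\qquad S_{vw}(z)=S_v(wz)S_w(z).
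\]
A reduced expression for $w$ exhibits $S_w(z)$ as a product with one factor of argument $s_i-s_j$ for each pair $i<j$ such that $w(i)>w(j)$. In particular $S_w(z)^{-1}={}^tS_w(z^{-1})$. The Bethe wave function is
\[
\Psi(z;x)=\sum_{w\in W}(wz)^xS_w(z)\qquad(x\in C).
\]
It satisfies
\begin{equation}\label{e:fe}
\Psi(z;x)=\Psi(wz;x)S_w(z),
\end{equation}
and consequently
\begin{equation}\label{e:sym}
\sum_{w\in W}\Psi(wz;x)(wz)^{-y}=\Psi(z;x)\,{}^t\Psi(z^{-1};y).
\end{equation}

\begin{lem}[Lieb--Wu]\label{l:eigen}
Suppose $s_i-s_j\ne U$ for all $i<j$. Then the columns of $\Psi(z;\cdot)$ extend to antisymmetric solutions of $Hf=-\sum_j(z_j+z_j^{-1})f$.
\end{lem}
\begin{proof}
Let $\phi(x)$ be the sum defining $\Psi$, taken for all $x\in\Z^N$. Suppose $x_i=x_{i+1}$, and group the terms $w$ and $r_iw$. Since $1+S_i(\Delta)$ is a multiple of $1-\Pi_i$, we get $\Pi_i\phi(x)=-\phi(x)$. Thus the extension exists.

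Both sides of the equation vanish where three coordinates coincide. At any other $x\in C$ we compare the equation with the free equation satisfied by $\phi$. The difference is the sum of
\[
\phi(x+\one_i)+\phi(x-\one_{i+1})+\Pi_i\bigl(\phi(x+\one_{i+1})+\phi(x-\one_i)\bigr)+U\phi(x)
\]
over the $i$ with $x_i=x_{i+1}$. Let $a,b$ be the entries of $wz$ in places $i,i+1$, and put $\Delta=s(a)-s(b)$. The terms $w$ and $r_iw$ contribute $(wz)^xAS_w(z)$, where
\[
A=a+b^{-1}+(b+a^{-1})\Pi_i+U+\bigl(b+a^{-1}+(a+b^{-1})\Pi_i+U\bigr)S_i(\Delta).
\]
On the eigenspaces $\Pi_i=1$ and $\Pi_i=-1$ the operator $S_i(\Delta)$ equals $-1$ and $(\Delta+U)/(\Delta-U)$ respectively. In both cases $A=0$.
\end{proof}

\begin{lem}\label{l:zeros}
The Laurent polynomial
\[
Q(z;x)=\Psi(z;x)\prod_{i<j}(s_i-s_j-U)
\]
is divisible by $\prod_{i<j}(z_i-z_j)$. It also vanishes wherever
\begin{equation}\label{e:wheel}
s_i-s_j=s_j-s_l=U\quad\text{for some }i<j<l.
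\end{equation}
\end{lem}
\begin{proof}
Consider a generic point with $z_i=z_j$, and choose $v\in W$ with $v(i)=1$ and $v(j)=2$. Then $\Psi(vz;x)=\Psi(vz;x)S_1(0)$, so $\Psi(vz;x)=0$. By \eqref{e:fe}, $\Psi(z;x)=0$.

Next consider a generic point of a component of \eqref{e:wheel}. Choose $v$ sending $i,j,l$ to $1,2,3$, and let $w_0=r_1r_2r_1$. In
\[
\Psi(z;x)=\Psi(w_0vz;x)\,S_{w_0}(vz)\,S_v(z)
\]
the outer factors are regular at this point. There $(s_i-s_j-U)(s_j-s_l-U)S_{w_0}(vz)$ is a multiple of $(1-\Pi_1)(1-2\Pi_2)(1-\Pi_1)$. This product is twice the sum in \eqref{e:wedge}, so it is zero.
\end{proof}

We call two consecutive entries of $z$ a \emph{pair with centre $b$} if their $s$-values are $b-u$ and $b+u$, in this order.

\begin{lem}\label{l:pair}
Suppose $(z_i,z_{i+1})$ is a pair with centre $b$. Consider vectors having the factor $\eps$ in places $i,i+1$, and assume that the factors of the operators $S_w(z)$ below are finite.
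\begin{enumerate}
\item If $w(i)>w(i+1)$, then $S_w(z)$ annihilates these vectors.
\item If $w=r_ir_{i+1}$, then $S_w(z)$ maps $\eps\otimes v$ in places $i,i+1,i+2$ to
\[
\frac{b-s_{i+2}+u}{b-s_{i+2}-u}\;v\otimes\eps .
\]
\item If $(z_{i+2},z_{i+3})$ is a pair with centre $b'$ and $w$ exchanges the two pairs, then $S_w(z)$ multiplies $\eps\otimes\eps$ by $(b-b'+U)/(b-b'-U)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) we can take a reduced expression ending with $r_i$, and $S_i(-U)=-\frac12(1+\Pi_i)$ annihilates $\eps$. In (2) we may assume $i=1$. Put $\Delta=b-u-s_3$. By \eqref{e:wedge} we have $(1-\Pi_2)(\eps\otimes v)=-v\otimes\eps$. Hence
\begin{align*}
(U-\Delta\Pi_1)\bigl(U-(\Delta+U)\Pi_2\bigr)(\eps\otimes v)
&=(\Delta+U)\bigl(U(1-\Pi_2)(\eps\otimes v)+\Delta\,v\otimes\eps\bigr)\\
&=(\Delta+U)(\Delta-U)\,v\otimes\eps .
\end{align*}
Division by $(\Delta-U)\Delta$ gives (2). Applying (2) twice gives (3).
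\end{proof}

\section{A nested contour integral}\label{s:contour}

Choose radii $1=R_1<R_2<\dots<R_N$ such that $R_j-R_j^{-1}>R_i+R_i^{-1}+U+1$ for $i<j$. For $x,y\in C$ define
\begin{equation}\label{e:K}
K(x,y)=\oint_{|z_1|=R_1}\!\!\cdots\oint_{|z_N|=R_N}\Psi(z;x)\,z^{-y}\prod_{j=1}^N\frac{dz_j}{2\pi\ii\,z_j}.
\end{equation}
By Cauchy's theorem this does not depend on the choice of the radii.

\begin{thm}[Inversion formula, first form]\label{t:first}
We have $K(x,y)=\delta(x,y)$ for all $x,y\in C$.
\end{thm}

This is a formula of the type studied in \cite{TW,IFS}. We prove half of it now. The other half will follow from the symmetry $K(y,x)=K(x,y)^*$, which the residue calculus makes visible. Theorem~\ref{t:first} is not used before its proof is completed in Section~\ref{s:inversion}.

\begin{lem}\label{l:half}
Let $N\ge2$ and assume that Theorem~\ref{t:first} holds for $N-1$ electrons. Then $K(x,y)=\delta(x,y)$ whenever $x_N\le y_N$.
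\end{lem}
\begin{proof}
The integral in $z_N$ is the constant term of the Laurent expansion at $z_N=\infty$. The term $w$ depends on $z_N$ through $z_N^{x_{w(N)}-y_N}S_w(z)$, and $S_w(z)$ is bounded as $z_N\to\infty$. Hence this term contributes only if $x_{w(N)}=x_N=y_N$. This settles the case $x_N<y_N$.

Let $x_N=y_N$, and write a contributing $w$ as $c_lw'$, where $l=w(N)$, $c_l=r_lr_{l+1}\cdots r_{N-1}\in W_x$ and $w'\in\mathfrak S_{N-1}$. Then $S_w(z)\to\sgn(c_l)\Pi_{c_l}S_{w'}(z)$ as $z_N\to\infty$. Let $x',y'$ be obtained by deleting the last coordinates. By assumption,
\[
K(x,y)=\sum_{l\,;\,x_l=x_N}\sgn(c_l)\Pi_{c_l}\bigl(\delta(x',y')\otimes1\bigr).
\]
This equals $\delta(x,y)$, because $W_x$ is the disjoint union of the cosets $c_lW_{x'}$.
\end{proof}

\section{Tempered Bethe wave functions}\label{s:tempered}

In this section we single out the wave functions that will occur in the Plancherel formula. The strings are those of \cite{Ta}, and their scattering amplitudes are known (cf.\ \cite{MG,EFGKK}).

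A \emph{cluster of type $0$} is a single momentum $\xi\in\C^\times$. For $m\ge1$ and $|\re\theta|<mu$ put
\[
\sigma_j=\theta+(2j-m)u,\qquad\zeta_j=\zeta(\sigma_j)\qquad(0\le j\le m).
\]
If $\sigma_j\in I$, which can happen only for $0<j<m$, let $\zeta_j$ be either root of $s(z)=\sigma_j$. The \emph{cluster of type $m$}, or string, with centre $\theta$ is the $2m$-tuple
\begin{equation}\label{e:string}
(\zeta_0,\ -\zeta_1^{-1},\zeta_1,\ \dots,\ -\zeta_{m-1}^{-1},\zeta_{m-1},\ -\zeta_m^{-1}).
\end{equation}
Its entries with $s$-value $\sigma_j$ are said to be of level $j$. The string is a succession of $m$ pairs, with centres $b_j=\sigma_j-u$ $(1\le j\le m)$. Put $\varpi_m(\theta)=\prod_{0<j<m}(\zeta_j+\zeta_j^{-1})$.

A cluster is called \emph{real} if $|\xi|=1$, or $\theta=\ii\Lambda$ with $\Lambda\in\R$, respectively. We identify the unit circle with $\T=\R/2\pi\Z$. A real cluster has a momentum $P\in\T$ and an energy $E_m(P)$, defined as follows: the product of its entries is $e^{\ii P}$, and the sum of $-(z+z^{-1})$ over its entries is $E_m(P)$. Thus $E_0(P)=-2\cos P$.

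For a real string write $\zeta_m=Re^{\ii\varphi}$ with $R>1$ and $|\varphi|<\pi/2$. Then $\zeta_0=-\bar\zeta_m$ and $mu=(R-R^{-1})\cos\varphi$. With $\kappa=(R^2+1)/(R^2-1)$ we find $P=(m-1)\pi-2\varphi$ and
\begin{gather}
E_m(P)=2\re\omega(\sigma_m)=mU\kappa=\sqrt{m^2U^2+8+8(-1)^{m-1}\cos P},\label{e:energy}\\
\frac{dP}{d\Lambda}=-2\re\frac1{\omega(\sigma_m)}=-\frac{E_m(P)}{|\omega(\sigma_m)|^2}.\label{e:jac}
\end{gather}
So $\Lambda\mapsto P$ is a diffeomorphism of $\R$ onto the complement of a point in $\T$. The velocities $v_m=dE_m/dP$ $(m\ge0)$ are non-constant real analytic functions on $\T$. Define
\begin{equation}\label{e:density}
d_0(P)=1,\qquad d_m(P)=\frac{2^mU^{2m-1}\,m!\,(m-1)!}{E_m(P)}\quad(m\ge1).
\end{equation}

A \emph{channel} is a sequence $\m=(m_1,\dots,m_k)$ of types whose clusters have $N$ entries in total. Let $n=n(\m)$ be the number of its zeros. Let $\eps_\m:V^{\otimes n}\to V^{\otimes N}$ be the isometry that inserts $\eps^{\otimes m_i}$ in the places of each string. Let $z$ be a succession of clusters of types $m_1,\dots,m_k$. We call $z$ \emph{regular} if no $\sigma_j$ equals $\pm2\ii$, and $s_i-s_j\notin U\Z$ whenever $i$ and $j$ lie in different clusters. Inside a string we have $s_i-s_j\le0$ for $i<j$. Hence all $S_w(z)$ are finite at a regular $z$, and we can define
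\[
\Psi_\m(x)=\Psi(z;x)\,\eps_\m\prod_{m_i\ge1}\varpi_{m_i}(\theta_i)^{-1}.
\]
For real clusters with momenta $P=(P_1,\dots,P_k)$ we write $\Psi_\m(P;x)$. The regular $P$ form an open subset of $\T^k$ of full measure. By Lemma~\ref{l:eigen},
\begin{equation}\label{e:eigen}
H\Psi_\m(P;\cdot)=E(P)\Psi_\m(P;\cdot),\qquad E(P)=\sum_iE_{m_i}(P_i).
\end{equation}

Let $W_\m$ be the group generated by the transpositions of two entries of the same level in a string. It fixes the $s$-values, so
\begin{equation}\label{e:sign}
S_{ww'}(z)=\sgn(w')S_w(z)\qquad(w'\in W_\m).
\end{equation}
When we sum over a coset of $W_\m$ and divide by the $\varpi_{m_i}$, two entries of level $j$ that stand in places $l<l'$ produce the factor $(-1)^{x_l}\chi_{x_{l'}-x_l}(\sigma_j)$, up to a sign independent of $x$. Here
\begin{equation}\label{e:chi}
\chi_g(\sigma_j)=\frac{\zeta_j^g-(-\zeta_j^{-1})^g}{\zeta_j+\zeta_j^{-1}}
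\end{equation}
is a polynomial in $\sigma_j$. Therefore $\Psi_\m$ does not depend on the choice of the roots. It is meromorphic in the centres $\theta_i$ on the whole strips $|\re\theta_i|<m_iu$.

\begin{thm}\label{t:tempered}
Let $z$ be regular. Then $S_w(z)\eps_\m=0$ unless $w$ keeps the levels of each string in increasing order. Suppose that $w$ does so and that all clusters are real. Then the product $\pi_l$ of the first $l$ entries of $wz$ satisfies $|\pi_l|\ge1$, with equality if and only if these entries form a union of clusters.
\end{thm}
\begin{proof}
Suppose $w$ places an entry of level $j$ before an entry of level $j-1$ of the same string. For a suitable $w'\in W_\m$, the element $ww'$ reverses the $j$-th pair of this string. The first assertion follows from \eqref{e:sign} and Lemma~\ref{l:pair}(1).

The product of a whole real cluster has modulus $1$. A non-empty proper initial segment of a real string, arranged by increasing level, has a product of modulus $R$ or $R|\zeta_j|^{\pm1}$ with $0<j<m$. The point $\sigma_j$ lies on the open chord from $\sigma_0$ to $\sigma_m$ of the ellipse $|\zeta|=R$. Hence $1\le|\zeta_j|<R$, and the second assertion follows.
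\end{proof}

For a channel consisting of one cluster we write $\psi_m$ for $\Psi_{(m)}$. Thus $\psi_0(P;x)=e^{\ii Px}\,\mathrm{id}_V$. For $m\ge1$, Theorem~\ref{t:tempered} and \eqref{e:sign} give
\begin{equation}\label{e:bound}
\psi_m(P;x)=\zeta_0^{x_1}(-\zeta_m)^{-x_{2m}}\prod_{j=1}^{m-1}(-1)^{x_{2j}}\chi_{x_{2j+1}-x_{2j}}(\sigma_j)\ \eps^{\otimes m}.
\end{equation}
This is $e^{\ii Px_{2m}}$ times a function of the gaps $x_{l+1}-x_l$.

\begin{prop}\label{p:norm}
For $N=2m$ we have
\[
\sum_{x\in C,\ x_{2m}=0}|W_x|^{-1}|\psi_m(P;x)|^2=\frac1{d_m(P)}.
\]
\end{prop}
\begin{proof}
Put $\tau=R^{-2}$. Since $\chi_0=0$, the sum factorizes over the gaps. Each of the $m$ gaps inside a pair gives $\frac12+\sum_{g\ge1}\tau^g=\kappa/2$. For the other gaps write $\sigma_j=X+\ii\Lambda$ and $T=\tau+\tau^{-1}$. Summing the four geometric series that arise from \eqref{e:chi}, we get
\[
\sum_{g\ge1}\tau^g|\chi_g(\sigma_j)|^2=\frac{\tau^{-1}-\tau}{T^2-4-X^2(T+2)-\Lambda^2(T-2)}.
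\]
The denominator vanishes for $X=mu$, because $\sigma_m$ lies on the ellipse $|\zeta|=R$. Hence it equals $(T+2)(m^2u^2-X^2)=(T+2)U^2j(m-j)$, and the sum is $1/(\kappa U^2j(m-j))$. The total product is $\kappa\,2^{-m}U^{2-2m}((m-1)!)^{-2}$. Now use $\kappa=E_m/(mU)$.
\end{proof}

For a real cluster of type $0$ put $\theta=s(\xi)=2\ii\sin P$.

\begin{prop}\label{p:exchange}
Let $P$ be regular. Suppose $(\m',P')$ is obtained from $(\m,P)$ by exchanging two adjacent clusters, of types $m,m'$ and with parameters $\theta,\theta'$, in this order. Then $\Psi_\m(P;x)=\Psi_{\m'}(P';x)\,\mathcal S_{mm'}$, where
\begin{gather*}
\mathcal S_{00}=\frac{U-(\theta-\theta')\Pi}{\theta-\theta'-U},\qquad
\mathcal S_{m0}=\mathcal S_{0m}=\frac{\theta-\theta'+mu}{\theta-\theta'-mu},\\
\mathcal S_{mm'}=\prod_{j=1}^m\prod_{j'=1}^{m'}\frac{b_j-b'_{j'}+U}{b_j-b'_{j'}-U}\qquad(m,m'\ge1).
\end{gather*}
Here $\Pi$ exchanges the spins of the two electrons. All these factors are unitary.
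\end{prop}
\begin{proof}
The formulas follow from \eqref{e:fe} and Lemma~\ref{l:pair}(2), (3). They are unitary because $\theta-\theta'$ is imaginary and complex conjugation permutes the numbers $b_j-b'_{j'}$ up to an overall sign.
\end{proof}

\section{A partial sum of plane waves}\label{s:partial}

In this section we rewrite $K$ in terms of wave functions in which some electrons are bound into pairs. Fix $\rho<1$ so close to $1$ that $|\re s(\xi)|<u/2$ on the annulus $A=\{\xi\,;\,\rho^2<|\xi|<\rho^{-2}\}$. Put
\[
D=\C\setminus\bigl((I-u)\cup(I+u)\bigr).
\]
Let $N=2p+n$. For $b\in D^p$ and $\xi\in A^n$ put
\begin{equation}\label{e:zpairs}
z=\bigl(\zeta(b_1-u),-\zeta(b_1+u)^{-1},\dots,\zeta(b_p-u),-\zeta(b_p+u)^{-1},\xi_1,\dots,\xi_n\bigr).
\end{equation}
Let $\eps_p:V^{\otimes n}\to V^{\otimes N}$ be the map $v\mapsto\eps^{\otimes p}\otimes v$, and define
\[
\Phi(b,\xi;x)=\Psi(z;x)\,\eps_p,\qquad c(b)=\prod_{\alpha<\beta}\frac{b_\alpha-b_\beta}{b_\alpha-b_\beta-U}.
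\]
By Lemma~\ref{l:pair}(1), $\Phi$ is the partial sum of $(wz)^xS_w(z)\eps_p$ over those $w$ that reverse none of the $p$ pairs. We also put $t=r_1r_3\cdots r_{2p-1}$.

\begin{lem}\label{l:B}
The function $B=\Phi/c$ is symmetric in $b_1,\dots,b_p$. It is holomorphic on $D^p\times A^n$ outside the hypersurfaces $\xi_l=-\zeta(b_\alpha-u)^{-1}$, and in particular wherever all $|\xi_l|\ge1$. If $D_1\subset D$ has positive distance from $I\pm u$, then $B$ is bounded on $D_1^p\times\T^n$.
\end{lem}
\begin{proof}
The symmetry follows from \eqref{e:fe} and Lemma~\ref{l:pair}(3). We have $\Psi(tz;x)=\Psi(z;x)S_t(tz)$, and the residue of $S_1(\Delta)$ at $\Delta=U$ is $2U\eps\,{}^t\eps$. Hence $(2U)^p\Phi$ is the quotient of $Q(tz;x)\eps_p$ by
\begin{multline*}
\prod_{\alpha<\beta}b_{\alpha\beta}(b_{\alpha\beta}-U)^2(b_{\alpha\beta}-2U)
\prod_{\alpha,l}\bigl(b_\alpha-u-s(\xi_l)\bigr)\bigl(b_\alpha-3u-s(\xi_l)\bigr)\\
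\times\prod_{l<l'}\bigl(s(\xi_l)-s(\xi_{l'})-U\bigr),
\end{multline*}
where $b_{\alpha\beta}=b_\alpha-b_\beta$. The last product has no zeros on $A^n$.

The $s$-values of $tz$ begin with $b_1+u,\,b_1-u,\,b_2+u,\,b_2-u,\dots$. By \eqref{e:wheel}, $Q(tz;x)$ vanishes on each of the hypersurfaces $b_{\alpha\beta}=U$, $b_{\alpha\beta}=2U$ and $s(\xi_l)=b_\alpha-3u$. By the first part of Lemma~\ref{l:zeros} it is also divisible by $b_{\alpha\beta}^2$ and by $\xi_l-\zeta(b_\alpha-u)$. Since
\begin{equation}\label{e:diff}
s(a)-s(a')=(a-a')\bigl(1+(aa')^{-1}\bigr),
\end{equation}
the second assertion follows.

Fix $\xi\in\T^n$ and let $b_\alpha\to\infty$, the other $b_\beta$ being fixed and generic. In each term of the partial sum $S_w(z)$ stays bounded. So does $\zeta(b_\alpha-u)^{x_i}\zeta(b_\alpha+u)^{-x_j}$, because $i<j$ and hence $x_i\le x_j$. Thus the Laurent expansion of $B$ at $b_\alpha=\infty$ has no positive powers. This holds for generic, and therefore for all, values of the other $b_\beta$. So $B(\cdot,\xi;x)$ is holomorphic on $(D\cup\{\infty\})^p$, and the last assertion follows from the maximum principle.
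\end{proof}

Let $\gamma$ be the ellipse $|\zeta(b+u)|=\rho^{-1}$, oriented counterclockwise. It surrounds $I-u$ and lies in the strip $|\re b+u|<u/2$. Let $d\xi$ be the Haar probability measure on $\T^n$, and put
\[
\mu(b)=\frac{-2U}{\omega(b-u)\,\omega(b+u)}.
\]

\begin{prop}[Inversion formula, second form]\label{p:second}
For $x,y\in C$,
\[
K(x,y)=\sum_{2p+n=N}\frac1{p!\,n!}\oint_{\gamma^p}c(b)c(-b)F_p(b)\,\frac{db}{(2\pi\ii)^p},
\]
where
\[
F_p(b)=\prod_{\alpha=1}^p\mu(b_\alpha)\int_{\T^n}B(b,\xi;x)\,{}^tB(-b,\xi^{-1};y)\,d\xi .
\]
\end{prop}
\begin{proof}
Put $G(z)=\Psi(z;x)z^{-y}$, and let $\Gamma$ be the circle $|z|=\rho$. By a matching we mean a set $M$ of disjoint index pairs $(i,l)$ with $i<l$. We call the second members $l$ bound, and all other indices free. Let $G_M$ be the iterated residue of $G$ with respect to $dz_l/z_l$ at $z_l=\zeta(s_i-U)$ for $(i,l)\in M$. In other words, we multiply $G$ by $-(s_i-s_l-U)/\omega(s_l)$ for each $(i,l)\in M$ and then restrict.

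We take $R_2,\dots,R_N$ large and claim the following for $j=1,\dots,N$. The kernel $K$ is the sum, over the matchings $M$ of $\{1,\dots,j\}$, of the integrals of $G_M$, where the free variables among $z_1,\dots,z_j$ run over $\Gamma$ and $z_{j+1},\dots,z_N$ run over their original circles.

First we check that $G_M$ is regular on this contour. For indices up to $j$, we have $|\re s_h|<u/2$ if $h$ is free and $|\re s_l+U|<u/2$ if $l$ is bound. So a remaining factor $s_h-s_l-U$ of the denominator can vanish only if $(i,l)\in M$ and $h\ne i$ is free. It then equals $s_h-s_i$. Up to sign, this factor occurs at most once if $h$ is unmatched, and at most twice if $(h,l')\in M$. By Lemma~\ref{l:zeros} the numerator contains $z_h-z_i$. In the second case it also contains $z_{l'}-z_l$, which is divisible by $s_h-s_i$. By \eqref{e:diff}, only $1+(z_hz_i)^{-1}$ can be left in the denominator, and this has no zeros on $\Gamma\times\Gamma$.

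The claim is clear for $j=1$. Assume it for $j-1$, fix generic values of the other variables, and shrink the circle of $z_j$ to $\Gamma$. For $i<j$ the point $s_i-U$ lies outside the ellipse $s(\Gamma)$. So the only possible poles between the two circles are the simple poles $z_j=\zeta(s_i-U)$. There are three cases.
\begin{itemize}
\item If $i$ is bound, the pole is cancelled by the zero \eqref{e:wheel}.
\item If $(i,l)\in M$, the pole is at $z_j=z_l$, and it is cancelled by the factor $z_j-z_l$ of $Q$.
\item If $i$ is unmatched, the residue is $G_{M\cup\{(i,j)\}}$.
\end{itemize}
This proves the claim.

For $j=N$ all free variables lie on the same circle, and we can symmetrize. Take the residue of \eqref{e:sym} at $z_{2\alpha-1}=\zeta(s_{2\alpha}-U)$ for $1\le\alpha\le p$. On the left hand side the term $w$ contributes only if $w(2\alpha)<w(2\alpha-1)$ for all $\alpha$. It then gives $G_M$, with relabelled variables, for $M=\{(w(2\alpha),w(2\alpha-1))\}_\alpha$. Each matching with $p$ pairs arises from exactly $p!\,n!$ elements $w$.

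On the right hand side use $\Psi(z^{-1};y)=\Psi(tz^{-1};y)S_t(z^{-1})$. If $z$ is given by \eqref{e:zpairs}, then $tz^{-1}$ is the point \eqref{e:zpairs} for $(-b,\xi^{-1})$. Hence the residue is
\[
\prod_{\alpha=1}^p\frac{-2U}{\omega(b_\alpha-u)}\cdot\Phi(b,\xi;x)\,{}^t\Phi(-b,\xi^{-1};y).
\]
The integral over $z_{2\alpha}\in\Gamma$ with respect to $dz_{2\alpha}/z_{2\alpha}$ becomes the integral over $b_\alpha\in\gamma$ with respect to $db_\alpha/\omega(b_\alpha+u)$, since the substitution changes both the sign and the orientation. Finally, for $b\in\gamma^p$, Lemma~\ref{l:B} shows that the poles in $\xi_l$ satisfy $|\xi_l|<\rho$ or $|\xi_l|=\rho^{-1}$. So we can move each $\xi_l$ from $\Gamma$ to $\T$.
\end{proof}

The cancellation followed by symmetrization in this proof is the counterpart of the argument for \cite[Proposition~4.3]{HOS}.

The function $B$ has cuts, which the members of a string will have to cross. The next lemma shows that on a string these cuts disappear. Let $\m=(m_1,\dots,m_q,0,\dots,0)$ with $m_i\ge1$ and $\sum m_i=p$. For $\theta=(\theta_1,\dots,\theta_q)$ let $b(\theta)\in\C^p$ be the list of the centres of the pairs in the $q$ strings. Put
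\begin{equation}\label{e:Bm}
B_\m(\theta,\xi;x)=\frac{\Psi_\m(x)}{c(b(\theta))}=\frac{B(b(\theta),\xi;x)}{\prod_i\varpi_{m_i}(\theta_i)}.
\end{equation}
The second equality holds when $b(\theta)\in D^p$.

\begin{lem}\label{l:nocut}
The function $B_\m$ is holomorphic near every point with $|\re\theta_i|<m_iu$ for all $i$ and $\xi\in\T^n$. It is bounded on the set where $|\re\theta_i|\le(m_i-\frac12)u$ for all $i$ and $\xi\in\T^n$.
\end{lem}
\begin{proof}
By \eqref{e:chi}, $B_\m$ is meromorphic on the product of the strips and $A^n$. Its poles lie on hypersurfaces $\theta_i-\theta_{i'}=hu$ or $\theta_i=s(\xi_l)+hu$ with $h\in\Z$. One of the second kind meets $\xi\in\T^n$ only if $|h|<m_i$.

Each hypersurface that we have to consider is connected. It contains a point with $b(\theta)\in D^p$ and $|\xi_{l'}|\ge1$ for all $l'$. For the first kind, take all imaginary parts of $\theta$ large. For the second kind, take $|\xi_l|>1$ with $\re s(\xi_l)\ne0$, and the imaginary parts of the other centres large. At such a point $B_\m$ is holomorphic by \eqref{e:Bm} and Lemma~\ref{l:B}. Hence none of these hypersurfaces is polar.

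In the $i$-th closed strip, surround by small disjoint loops the segments on which one of $\sigma_1,\dots,\sigma_{m_i-1}$ lies in $I$. When all $\theta_i$ are on or outside these loops, $B_\m$ is bounded by \eqref{e:Bm} and Lemma~\ref{l:B}. The maximum principle, applied in each variable, extends the bound to the interiors.
\end{proof}

\section{Inversion and Plancherel formula}\label{s:inversion}

We begin with the second stage of the residue calculus. The following lemma is a version of the string expansion of \cite{BC}.

\begin{lem}\label{l:strings}
Let $F$ be symmetric and holomorphic on $D^p$. Assume that $F=O\bigl(\prod_\alpha(1+|b_\alpha|)^{-2}\bigr)$ on $D_1^p$ for every $D_1$ as in Lemma~\ref{l:B}. Then
\begin{multline*}
\frac1{p!}\oint_{\gamma^p}c(b)c(-b)F(b)\frac{db}{(2\pi\ii)^p}\\
=\sum_{q}\frac1{q!}\sum_{\substack{m_1+\dots+m_q=p\\ m_i\ge1}}
\int\det\Bigl[\frac{U^{m_i}}{\theta_j-\theta_i+(m_i+m_j)u}\Bigr]_{i,j}F(b(\theta))\frac{d\theta}{(2\pi\ii)^q},
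\end{multline*}
where $\theta_i$ runs upward along the line $\re\theta_i=-(m_i-\frac12)u$.
\end{lem}
\begin{proof}
By Cauchy's determinant formula,
\[
c(b)c(-b)=\sum_{\pi\in\mathfrak S_p}\sgn(\pi)\prod_\alpha\frac U{b_{\pi(\alpha)}-b_\alpha+U}.
\]
No pole occurs while all variables stay in the strip $|\re b+u|\le u/2$. So we can replace $\gamma$ by the union of the upward line $\re b=-u/2$ and the downward line $\re b=-3u/2$. Expand the integral accordingly, and call the variables on the first line marked.

Fix $\pi$ and the set of marked variables. If a cycle of $\pi$ has no marked variable, translate all its variables simultaneously to the left. Its factors do not change and $F$ tends to zero, so this term vanishes. Otherwise the cycles break into chains. Each chain consists of a marked variable $a$ followed by unmarked variables $a_1,\dots,a_{m-1}$, and it is followed by a marked variable $a'$. Its factors are
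\[
\frac U{a_1-a+U}\cdot\frac U{a_2-a_1+U}\cdots\frac U{a'-a_{m-1}+U}.
\]
Close the contours of $a_{m-1},\dots,a_1$ to the left, in this order. Each time the only pole is at the predecessor minus $U$. The result is $(-1)^{m-1}U^m/(a'-a+mU)$, with $F$ evaluated at $a,a-U,\dots,a-(m-1)U$.

The signs $(-1)^{m-1}$ turn $\sgn(\pi)$ into the sign of the induced permutation of the chains. There are $p!$ ways to distribute the indices over an ordered list of $q$ chains of given lengths, and each set of chains has $q!$ orderings. Substituting $a=\theta+(m-1)u$ for each chain gives the formula.
\end{proof}

For a channel $\m=(m_1,\dots,m_k)$ define
\begin{gather*}
\Theta_\m^\pm=\{P\in\T^k\,;\,\pm v_{m_1}(P_1)<\dots<\pm v_{m_k}(P_k)\},\\
d\nu_\m(P)=\prod_{i=1}^kd_{m_i}(P_i)\frac{dP_i}{2\pi}.
\end{gather*}
We can now state the main result.

\begin{thm}[Inversion formula, final form]\label{t:main}
For $x,y\in C$ and either choice of sign,
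\begin{equation}\label{e:main}
\delta(x,y)=\sum_\m\int_{\Theta_\m^\pm}\Psi_\m(P;x)\,\Psi_\m(P;y)^*\,d\nu_\m(P),
\end{equation}
where the sum is over all channels. The integrals converge absolutely.
\end{thm}
\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:first}]
We first show that $K(x,y)$ equals the right hand side of \eqref{e:main}. Since $\mu(b)=O(b^{-2})$, Lemma~\ref{l:B} allows us to apply Lemma~\ref{l:strings} to the functions $F_p$ in Proposition~\ref{p:second}. For a string of type $m$ we have
\[
\prod_{j=1}^m\mu(b_j)=\frac{(-2U)^m}{\omega(\sigma_0)\,\omega(\sigma_m)\,\varpi_m(\theta)^2},\qquad\varpi_m(-\theta)=(-1)^{m-1}\varpi_m(\theta).
\]
Moreover $-b(\theta)$ is a permutation of $b(-\theta)$, and $B$ is symmetric. Hence, with $\m=(m_1,\dots,m_q,0,\dots,0)$,
\begin{multline}\label{e:Fstring}
F_p(b(\theta))=\prod_{i=1}^q\frac{-(2U)^{m_i}}{\omega(\theta_i-m_iu)\,\omega(\theta_i+m_iu)}\\
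\times\int_{\T^n}B_\m(\theta,\xi;x)\,{}^tB_\m(-\theta,\xi^{-1};y)\,d\xi .
\end{multline}
By Lemma~\ref{l:nocut}, the right hand side is holomorphic and $O(\prod_i(1+|\theta_i|)^{-2})$ on the closed strips $|\re\theta_i|\le(m_i-\frac12)u$. On these strips the denominators $\theta_j-\theta_i+(m_i+m_j)u$ have real part at least $u$. So we can move every $\theta_i$ to the imaginary axis without meeting a singularity.

Let now $\theta_i=\ii\Lambda_i$. The function $B_\m$ commutes with complex conjugation, so the last factor in \eqref{e:Fstring} is $B_\m(\theta,\xi;y)^*$. The $i$-th scalar factor is $(2U)^{m_i}|\omega(\theta_i+m_iu)|^{-2}$. By Cauchy's formula, the determinant in Lemma~\ref{l:strings} equals
\[
\prod_{i}\frac{U^{m_i-1}}{m_i}\prod_{i<j}\frac{(\Lambda_i-\Lambda_j)^2+(m_i-m_j)^2u^2}{(\Lambda_i-\Lambda_j)^2+(m_i+m_j)^2u^2}.
\]

We compare this with $|c(b(\theta))|^2$. The factors of $c$ inside a string of type $m$ give $\prod_{j<j'}\frac{j'-j}{j'-j+1}=1/m!$. Consider two strings of types $m,m'$, and let $\Lambda$ be the difference of their parameters. The factors between them telescope in the index of the first string. Their squared modulus is
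\[
\prod_h\frac{\Lambda^2+(m-1+h)^2u^2}{\Lambda^2+(m+1+h)^2u^2}=\frac{\Lambda^2+(m-m')^2u^2}{\Lambda^2+(m+m')^2u^2},
\]
where $h=1-m',3-m',\dots,m'-1$. Therefore the determinant equals
\[
|c(b(\theta))|^2\prod_iU^{m_i-1}\,m_i!\,(m_i-1)!.
\]
By \eqref{e:Bm}, \eqref{e:jac} and \eqref{e:density} we obtain
\[
K(x,y)=\sum_{\m=(m_1,\dots,m_q,0,\dots,0)}\frac1{q!\,n!}\int_{\T^{q+n}}\Psi_\m(P;x)\Psi_\m(P;y)^*\,d\nu_\m(P).
\]
The integrands are bounded, by Lemma~\ref{l:nocut} and the above formula for $|c|^2$.

By Proposition~\ref{p:exchange}, the product $\Psi_\m(P;x)\Psi_\m(P;y)^*$ is invariant under permutations of the clusters. So we may sum over all channels instead, with the weight $1/k!$ for a channel of $k$ clusters. The velocities of the clusters are distinct almost everywhere. Ordering the clusters by velocity, we obtain the right hand side of \eqref{e:main}.

In particular $K(y,x)=K(x,y)^*$. We now prove $K=\delta$ by induction on $N$, the case $N=1$ being obvious. If $x_N\le y_N$, we use Lemma~\ref{l:half}. If $x_N>y_N$, then $K(x,y)=K(y,x)^*=0$ by the same lemma.
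\end{proof}

Define the Hilbert spaces
\[
\mathcal K^\pm=\bigoplus_\m L^2\bigl(\Theta_\m^\pm,d\nu_\m;V^{\otimes n(\m)}\bigr),
\]
and let $E$ act on them as multiplication by the energy in \eqref{e:eigen}. For finitely supported $f\in\mathcal H$ and for $\phi=(\phi_\m)\in\mathcal K^\pm$ put
\begin{align*}
(\mathcal F^\pm f)_\m(P)&=\sum_{y\in C}|W_y|^{-1}\Psi_\m(P;y)^*f(y)\qquad(P\in\Theta_\m^\pm),\\
\J^\pm\phi(x)&=\sum_\m\int_{\Theta_\m^\pm}\Psi_\m(P;x)\phi_\m(P)\,d\nu_\m(P).
\end{align*}

We shall compare $\J^\pm$ with the free motion of the clusters. Given $\m$, cut $x\in C$ into consecutive pieces $x^{(1)},\dots,x^{(k)}$ of the sizes of the clusters. Let $C_\m\subset C$ be the set where the inequalities between different pieces are strict. Put
\[
\J_0\phi(x)=\sum_{\m\,;\,x\in C_\m}\int_{\Theta_\m^\pm}\Bigl(\bigotimes_{i=1}^k\psi_{m_i}(P_i;x^{(i)})\Bigr)\phi_\m(P)\,d\nu_\m(P).
\]
Suppose that in one summand we let the pieces vary independently, without the condition $x\in C_\m$. By Parseval's identity and Proposition~\ref{p:norm}, the resulting function has norm exactly $\|\phi_\m\|$. In particular $\J_0:\mathcal K^\pm\to\mathcal H$ is bounded.

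\begin{prop}\label{p:wave}
The map $\J^\pm$ is an isometry of $\mathcal K^\pm$ into $\mathcal H$ with $H\J^\pm=\J^\pm E$. It is the wave operator, that is,
\begin{equation}\label{e:wave}
\J^\pm\phi=\lim_{t\to\pm\infty}e^{\ii tH}\J_0\,e^{-\ii tE}\phi\qquad(\phi\in\mathcal K^\pm).
\end{equation}
\end{prop}
\begin{proof}
Let $\phi$ be smooth and supported in a small box of regular points of one $\Theta_\m^\pm$. We take the box so small that the velocities of the clusters range over disjoint closed intervals, and that the roots $\zeta_j$ can be chosen smoothly. Such functions span a dense subspace of $\mathcal K^\pm$.

Write $\J^\pm e^{-\ii tE}\phi=\sum_wT_w(t)$ according to the terms of $\Psi$, and consider a non-zero term. Cut $wz$ after each place $l$ with $|\pi_l|=1$. By Theorem~\ref{t:tempered}, each of the resulting blocks $\beta$ is a union of clusters. Let $P_\beta$ be its total momentum and $X_\beta$ the last coordinate of $x$ in it. Let $g$ be the family of the gaps $x_{l+1}-x_l$ inside the blocks. Then
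\[
T_w(t)(x)=\int\exp\Bigl(\ii\sum_\beta P_\beta X_\beta-\ii\,tE(P)\Bigr)h_w(P,g)\,dP.
\]
Here $h_w$ is smooth and compactly supported in $P$. It decays exponentially in $g$ together with its derivatives, since $|\pi_l|>1$ inside the blocks. By Parseval's identity, any integral of this form is bounded in the $\ell^2$-norm with respect to $(X,g)$, uniformly in $t$. In particular $\J^\pm\phi\in\mathcal H$.

Suppose that some block contains two clusters $i\ne j$. Integrate by parts along $\partial_{P_i}-\partial_{P_j}$. This vector field annihilates every $P_\beta$, and it maps $E$ to a difference of velocities, which does not vanish. Hence $\|T_w(t)\|=O(|t|^{-1})$.

Suppose next that every block is a single cluster, and let $X_i$ be the coordinate belonging to the $i$-th cluster of $\m$. Enlarge the intervals of velocities slightly, keeping them disjoint. Repeated integration by parts in the $P_i$ shows that, up to an error tending to $0$ in $\ell^2$, the term $T_w(t)$ is concentrated on the set where each $X_i/t$ lies in the $i$-th interval and $|g|\le|t|^{1/2}$. As $t\to\pm\infty$, we have $X_{i+1}-X_i\ge\eta|t|$ on this set, with some $\eta>0$. So this set does not meet $C$ unless $w$ keeps the clusters in their original order, that is, unless $w\in W_\m$. In that case it lies in $C_\m$.

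The terms with $w\in W_\m$ add up to the tensor product in the definition of $\J_0$. Consequently, as $t\to\pm\infty$,
\[
\bigl\|\J^\pm e^{-\ii tE}\phi-\J_0e^{-\ii tE}\phi\bigr\|\to0.
\]
If $\phi'$ is another function of the same kind, then $(\J_0e^{-\ii tE}\phi,\J_0e^{-\ii tE}\phi')$ tends to $(\phi,\phi')$. For equal channels this follows from the isometry noted before the proposition. For different channels the sets of concentration are eventually disjoint, because the positions of the gaps larger than $|t|^{1/2}$ determine $\m$.

By \eqref{e:eigen} and the boundedness of $H$ we have $e^{-\ii tH}\J^\pm\phi=\J^\pm e^{-\ii tE}\phi$. Since $e^{-\ii tH}$ is unitary, we obtain \eqref{e:wave} and $(\J^\pm\phi,\J^\pm\phi')=(\phi,\phi')$. The general case follows by density.
\end{proof}

\begin{thm}[Plancherel theorem]\label{t:plancherel}
For finitely supported $f\in\mathcal H$,
\[
\|f\|^2=\sum_\m\int_{\Theta_\m^\pm}|(\mathcal F^\pm f)_\m(P)|^2\,d\nu_\m(P).
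\]
The transform $\mathcal F^\pm$ extends to a unitary map of $\mathcal H$ onto $\mathcal K^\pm$ with inverse $\J^\pm$, and it carries $H$ to $E$. In particular the wave operators \eqref{e:wave} are asymptotically complete. The scattering operator $\mathcal F^+\J^-$ reverses the order of the clusters, keeps their types and momenta, and acts by the ordered product of one factor from Proposition~\ref{p:exchange} for every two clusters.
\end{thm}
\begin{proof}
The first formula follows from \eqref{e:main}. On finitely supported functions $\mathcal F^\pm$ agrees with the adjoint of the isometry $\J^\pm$. Thus this adjoint is also isometric, and $\J^\pm$ is unitary. Reversing the order of the clusters maps the sets $\Theta^-_\m$ onto the sets $\Theta^+_\m$ and preserves the measures. So the last assertion follows by applying Proposition~\ref{p:exchange} repeatedly in the definition of $\J^-$.
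\end{proof}

The operator $H$ commutes with the translation $x\mapsto x+(1,\dots,1)$. Hence it is a direct integral of operators $H(P)$ over the total momentum $P\in\T$.

\begin{cor}\label{c:bound}
The spectrum of $H$ is purely absolutely continuous. It is the union over all channels of the sets $J_{m_1}+\dots+J_{m_k}$, where
\[
J_0=[-2,2],\qquad J_m=\bigl[\,mU,\sqrt{m^2U^2+16}\,\bigr]\quad(m\ge1).
\]
If $N\ge2$, then the following hold for almost every $P$.
\begin{enumerate}
\item $H(P)$ has no singular continuous spectrum.
\item If $N$ is odd, then $H(P)$ has no eigenvalue.
\item If $N=2m$, then $E_m(P)$ is the only eigenvalue of $H(P)$, and it is simple. Its eigenfunction is the spin singlet \eqref{e:bound}, whose squared norm is $d_m(P)^{-1}$.
\end{enumerate}
\end{cor}
\begin{proof}
In every channel $E$ is a non-constant real analytic function on $\T^k$. This gives the first two statements. The transform carries the translation to multiplication by $e^{\ii(P_1+\dots+P_k)}$. If $k\ge2$, then $(\partial_{P_1}-\partial_{P_2})E$ has no zeros on $\Theta_\m^\pm$. So this channel contributes only absolutely continuous spectrum to $H(P)$. For $N\ge2$ a channel with $k=1$ exists only if $N=2m$. It contributes the line spanned by $\psi_m(P;\cdot)$, whose norm is given by Proposition~\ref{p:norm}.
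\end{proof}

\begin{rem}
The density \eqref{e:density} has been obtained in two independent ways: from the norm of the bound state in Proposition~\ref{p:norm}, and from the residues in the proof of Theorem~\ref{t:main}.

Takahashi's pure spin strings do not appear in \eqref{e:main}. On the infinite chain the spins of the unbound electrons simply form the multiplicity space $V^{\otimes n(\m)}$.

Our results concern finitely many electrons on $\Z$. We make no assertion about the string hypothesis on a finite ring or at positive density. The case $U<0$ follows from the case $U>0$ by the unitary equivalence noted in Section~\ref{s:bethe}, which changes the sign of all energies.
\end{rem}

\end{document}
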